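\documentclass[12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{nn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\CL}{\mathbb{L}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\lla}{\langle\!\langle}
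\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\vdim}{vdim}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Open FJRW theory in all dimensions]{Open FJRW theory and mirror symmetry for Fermat polynomials in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct genus-zero open FJRW theory, with descendents, for Fermat polynomials in any number of variables with their maximal symmetry groups, and we prove that it produces the mirror Landau--Ginzburg model. One count of disks gives a deformation of the mirror polynomial and a second gives a volume form. Their oscillatory integrals form the descendent $J$-function of the closed theory. In particular, without descendents the two counts are the universal unfolding in flat coordinates and Saito's primitive form. We also determine all wall-crossings. A mirror theorem of this kind was known in one and two variables. From three variables on, the disk counts can be obstructed, and we show that the obstruction can always be removed.
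\end{abstract}

\maketitle

\section{Introduction}

Let $y_1^{r_1}+\cdots+y_N^{r_N}$ be a Fermat polynomial with all $r_i\ge3$, equipped with its maximal group of diagonal symmetries. The state space of its Fan--Jarvis--Ruan--Witten (FJRW) theory \cite{FJR} has a basis $\phi_a$ indexed by
\[a\in\cN:=\prod_{i=1}^N\{0,\ldots,r_i-2\},\]
with dual basis $\phi^a=\phi_{(r_i-2-a_i)_i}$. The genus-zero invariants are
\begin{equation}\label{eq:closed}
\big\langle\phi_{a^1}\psi^{d_1},\ldots,\phi_{a^n}\psi^{d_n}\big\rangle=\int_{\Mbar_{0,n}}e(\cW_1)\cdots e(\cW_N)\,\psi_1^{d_1}\cdots\psi_n^{d_n}.
\end{equation}
Here $\cW_i=(R^1\pi_*\mathcal S_i)^\vee$ is the Witten bundle of $r_i$-spin curves with twists $a^1_i,\ldots,a^n_i$, and its Euler class is viewed as a rational class on $\Mbar_{0,n}$. Double brackets $\lla\cdots\rra$ denote the usual generating series, in which any number of further insertions $\sum t_{a,d}\phi_a\psi^d$ are added and unstable terms are omitted.

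The mirror of this theory is the singularity $W_0=-\sum_ix_i^{r_i}$, where the sign is chosen to suit \eqref{eq:closed}. Its oscillatory integrals are the linear functionals on
\[H:=\Omega^N_{\R[x]}[\hbar^{\pm1}]\big/(\hbar d+dW_0\wedge)\,\Omega^{N-1}_{\R[x]}[\hbar^{\pm1}],\]
a free $\R[\hbar^{\pm1}]$-module with basis $[x^adx]$, $a\in\cN$. Closed mirror symmetry \cite{HLSW} matches \eqref{eq:closed} with Saito's theory of $W_0$, but the mirror has to be given in advance. For toric manifolds, the mirror potential is instead \emph{produced} by counting disks \cite{CO,FOOO2}, and one would like the same for singularities.

The geometry needed for this was introduced by Buryak, Clader, and Tessler, who constructed the moduli space of graded $r$-spin disks and its real Witten bundle \cite{BCT1}, and then the open $r$-spin invariants \cite{BCT2}. Gross, Kelly, and Tessler showed that these invariants produce the mirror for $N=1$ \cite{GKT1}. They then constructed the open theory for $N=2$ and proved a mirror theorem and a wall-crossing theorem for it \cite{GKT2}. In this paper we treat all $N$. Since the case $N=1$ is known, we assume $N\geq2$ throughout.

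\subsection{The mirror theorem}

We count disks with $N$ graded spin structures, internal markings recorded by the variables $t_{a,d}$, boundary markings of $N$ kinds recorded by $x_1,\ldots,x_N$, and one further boundary marking, the root. The count depends on a \emph{system} of boundary conditions (Definition~\ref{def:system}), and it is a polyvector field
\[m\in\R[x][[t]]\otimes\Lambda^{\mathrm{even}}\R^N.\]
We call the system \emph{unobstructed} if $m$ is a function. In that case we write $W^o=m$ and call it the \emph{disk potential}. For $N=2$ every system is unobstructed, but for $N\ge3$ this is false (Remark~\ref{rmk:obstructed}).

\begin{thm}\label{thm:exist}
Unobstructed systems exist for every $N$.
\end{thm}

Given an unobstructed system, we define a volume form $\Omega^o=(1+O(t))\,dx$ by a second count of disks. These have a distinguished internal point in place of the root, and are weighted by the angles at which this point sees the boundary markings (Definition~\ref{def:Omega}). Our main result is the following.

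\begin{thm}\label{thm:mirror}
For every unobstructed system, $W^o|_{t=0}=W_0$, and in $H[[t]]$ we have
\begin{equation}\label{eq:main}
\Big[e^{(W^o-W_0)/\hbar}\,\Omega^o\Big]=[dx]+\frac1\hbar\sum_{a\in\cN}\bigg(\sum_{d\ge0}t_{a,d}(-\hbar)^d+\Big\langle\!\!\Big\langle\frac{\phi^a}{\hbar-\psi}\Big\rangle\!\!\Big\rangle\bigg)[x^adx].
\end{equation}
\end{thm}

The right-hand side is Givental's $J$-function with all descendents, divided by $\hbar$. The proof does not use closed mirror symmetry.

\begin{cor}\label{cor:primitive}
Set $t_{a,d}=0$ for $d>0$. Then $W^o$ is a universal unfolding of $W_0$, the form $\Omega^o$ represents the primitive form attached to the basis $\{[x^adx]\}$, and the $t_{a,0}$ are its flat coordinates.
\end{cor}

To describe the dependence on boundary conditions, give $x_i$ degree $1/r_i$ and $t_{a,d}$ degree $1-d-\sum_ia_i/r_i$. Give $x^k$ charge $k$ and $t_{a,d}$ charge $-a$ in $\prod_i\Z/r_i\Z$. A \emph{homogeneous deformation} is a series in $\R[x][[t]]$ of degree $1$ and charge $0$ that restricts to $W_0$ at $t=0$. Let $\cG$ be the group of substitutions $x_i\mapsto x_i+O(t)$ that preserve degree and charge.

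\begin{thm}\label{thm:wall}
\begin{enumerate}[(1)]
\item The disk potentials of all unobstructed systems form exactly one $\cG$-orbit.
\item The homogeneous deformations that satisfy \eqref{eq:main} with $dx$ in place of $\Omega^o$ form exactly one orbit of the volume-preserving subgroup of $\cG$. All of them are disk potentials.
\end{enumerate}
\end{thm}

\subsection{Related works}

Up to sign conventions, Theorem~\ref{thm:wall}(2) is the extension to all $N$ of the period formula and the transitivity of wall-crossing in \cite{GKT2}. See \cite{GKT3} for a survey of the subject. Tessler and Zhao constructed open theories with other boundary states, including one for $y_1^r+\cdots+y_N^r$ with $N$ odd and the diagonal group $\mu_r$ \cite{TZ1,TZ2}, and the genus-one open $r$-spin theory \cite{TZ3}. To our knowledge, the mirror had not been constructed from disk counts for any $N\ge3$.

Our boundary conditions are modeled on the positivity and forgetful conditions of \cite{BCT2,GKT2}. We express them by differential forms, and we allow them to depend on which marking is the root. The order-by-order removal of obstructions follows the method of \cite{FOOO1}, and the definition of the potential is that of \cite{FOOO1,CHL}. The higher components of $m$ resemble the contributions of disks of negative Maslov index in \cite{Aur}. The differential equation in Section~\ref{sec:volume} is a higher-dimensional form of the open WDVV equation of Solomon \cite{ST}. The use of boundary angles is inspired by the string topology of Lagrangian tori, through which Tonkonog related periods of disk potentials to closed descendents \cite{Ton}.

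We do not treat chain or loop polynomials, or higher genus. Nor do we treat the additional variables with twist $r_i-1$ that \cite{GKT2} includes for $N=2$. They lie outside the FJRW state space.

\subsection{Plan of the paper}

Section~\ref{sec:disks} describes the moduli spaces, the positivity condition, and the orientations. In Section~\ref{sec:potential} we define the disk potential and prove Theorem~\ref{thm:exist}. In Section~\ref{sec:volume} we define the volume form and derive its differential equations. Section~\ref{sec:proofs} contains the remaining proofs.

\section{Fermat disks and their Witten bundles}\label{sec:disks}

Write $[N]=\{1,\ldots,N\}$, let $\epsilon_1,\ldots,\epsilon_N$ be the standard basis of $\Z^N$, and let $1_S=\sum_{i\in S}\epsilon_i$. Set $\cN^{\mathrm{ext}}=\prod_i\{0,\ldots,r_i-1\}$.

\subsection{The moduli spaces}

A graded $r$-spin disk \cite[Section 2]{BCT1} is one half of a stable genus-zero curve with a conjugation. The curve carries a real $r$th root $S$ of $\omega$ twisted down at the markings. The bundle $J=S^\vee\otimes\omega$ has a real subbundle along the boundary of the disk, and the \emph{grading} orients this subbundle away from the special points. A boundary marking or half-node is \emph{legal} if the orientation reverses there, and \emph{illegal} otherwise.

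\begin{definition}
Let $B$ be a finite set of boundary markings, each with a \emph{type} $T(b)\subseteq[N]$. Let $I$ be a finite set of internal markings, each with an \emph{insertion} $(a,d)\in\cN^{\mathrm{ext}}\times\Z_{\ge0}$. A \emph{Fermat disk} is a stable disk with these markings and, for each $i$, a graded $r_i$-spin structure with internal twists $a_i$. For this structure, a marking $b$ is required to be legal of twist $r_i-2$ if $i\in T(b)$, and illegal of twist $0$ otherwise. A marking is \emph{simple} if $|T(b)|=1$, and a \emph{unit} if $T(b)=\emptyset$.
\end{definition}

Let $n_i$ be the number of markings with $i\in T(b)$, let $\kappa_i=n_i-1$, and let $A_i$ be the sum of the internal twists $a_i$. By \cite[Section 2]{BCT1}, the $i$th structure exists precisely when $\kappa_i\equiv A_i \bmod r_i$, and it is then unique. We only consider data satisfying these congruences.

Let $M$ be the moduli space of stable disks with markings $B$ and $I$, with all cyclic orders allowed. We give it the orbifold structure in which the $(r_1\cdots r_N)$th roots of the smoothing parameters are coordinates. It is a compact orbifold with corners, and it maps to each of the $N$ spin moduli spaces of \cite[Section 3]{BCT1}. It therefore carries the cotangent lines $\CL_j$, $j\in I$, and real Witten bundles $\cW_i$, whose fibers are the real sections of $J_i$. The rank of $\cW_i$ is
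\begin{equation}\label{eq:rank}
e_i=\kappa_i+\frac{2(A_i-\kappa_i)}{r_i},
\end{equation}
and on a smooth curve $J_i$ has degree $e_i-1$. A \emph{face} of $M$ is the closed locus where a boundary node separates the markings in a given way. If $B=\emptyset$, there is also a face where the boundary is contracted.

We use the following facts from \cite[Sections 2 and 4]{BCT1}, stated for one index $i$ with $r=r_i$.
\begin{enumerate}[(W1)]
\item At a Neveu--Schwarz boundary node, the two twists add up to $r-2$ and exactly one half-node is legal. The illegal twist is even, and $\cW_i$ is the direct sum of the Witten bundles of the two sides. At a Ramond boundary node, both half-nodes are illegal of twist $r-1$, and sections take the same value on them.
\item At an internal node, let $c\in\{0,\ldots,r-1\}$ be the twist on the disk side, and give the sphere side the twist $r-2-c$. Then $\cW_i$ is an extension of the Witten bundle of the disk by that of the sphere. It splits canonically if $c\ne r-1$.
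\item The bundles $\cW_i$ and $\CL_j$ are pulled back under forgetting a unit.
\item We have $H^1(J_i)=0$ whenever all twists are non-negative. For spheres, this also holds if one twist is $-1$.
\end{enumerate}

\subsection{Positivity}

A boundary node is \emph{$i$-positive} unless one of its half-nodes is illegal of twist $0$ for the $i$th structure. A node or face is \emph{positive} if it is $i$-positive for some $i$, and \emph{regular} otherwise. The half-nodes of a regular node have complementary types $S$ and $S^c$. A regular face is thus a product $M_1\times M_2$ of two moduli spaces of Fermat disks.

In \cite{BCT2}, sections are required to be positive on intervals near an illegal half-node. We extend $\cW_i$ across the positive faces in a different way, so that positivity becomes a condition at the node itself.

Fix $i$ and put $r=r_i$. Let $\nu$ be a Neveu--Schwarz $i$-positive node with illegal twist $c>0$. Over the corresponding nodal divisor, the legal side of $\nu$ is a Cartier divisor $C_\nu$ in the universal twisted curve. Define
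\[J_i^\sharp=J_i\otimes\mathcal O\Big(-\sum_\nu(r-1-c)\,C_\nu\Big).\]
This bundle has trivial monodromy at $\nu$. On the illegal side its coarse bundle is unchanged. On the legal side it acquires one more pole at the half-node, whose twist becomes $2r-2-c$ and which becomes illegal. Consequently, at \emph{every} $i$-positive node, Ramond or not, the two half-nodes of $J_i^\sharp$ are illegal and have twist at least $2$. They share one real fiber, which the grading orients. Let $\ev_\nu$ denote evaluation in this fiber.

\begin{lemma}\label{lem:positive}
On every Fermat disk, $H^1(J_i^\sharp)=0$, and $J_i^\sharp$ has a real section with $\ev_\nu>0$ at all $i$-positive nodes $\nu$.
\end{lemma}

\begin{proof}
Cut the curve at the Neveu--Schwarz $i$-positive nodes. By (W4), on each piece $H^1(J^\sharp_i)=0$, and the values of a section at the formerly legal half-nodes can be prescribed freely. Since the dual graph is a tree, we can order the pieces so that the illegal side of each cut node precedes its legal side. Choosing sections in this order, we can prescribe the difference of the two values at every cut node. Hence $H^1(J_i^\sharp)=0$.

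For the second claim, it suffices to treat one disk component. Indeed, sections can be rescaled to match at the $i$-positive nodes, there is no matching condition at the other boundary nodes, and sections extend over the spheres by (W2).

Suppose the component has $p\ge1$ half-nodes that are $i$-positive and $n$ legal points, and that $J_i^\sharp$ has degree $e-1$ on it. Then $e-1\equiv n\bmod 2$ and
\[re\ge(r-2)(n-1)+2p.\]
The $p$ half-nodes cut the boundary into $p$ arcs. Let $s$ be the number of arcs that contain an odd number of legal points. Then $s\le\min(n,p)$ and $s\equiv n\bmod 2$. The inequality gives $re\ge r(s-1)+2$, so $e-1>s-2$, and by parity $e-1\ge s$. Take a real section with one simple zero on each of the $s$ arcs and no other real zeros. It has the same sign, relative to the grading, at all $p$ half-nodes.
\end{proof}

The real sections of $J_i^\sharp$ therefore form a vector bundle $\cW_i^\sharp$, which equals $\cW_i$ away from the positive faces. Put
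\[E=\bigoplus_{i=1}^N\cW_i^\sharp\oplus\bigoplus_{j\in I}\CL_j^{\oplus d_j},\qquad \vdim M=\dim M-\operatorname{rank}E.\]
Let $O\subseteq E$ be the set of vectors whose $i$th component satisfies $\ev_\nu>0$ at every $i$-positive node, for every $i$.

\begin{obs}\label{obs:O}
The set $O$ is open, its fibers are convex and nonempty, and it does not meet the zero section over the positive faces. On a regular face, $E=E_1\boxplus E_2$ and $O=O_1\times O_2$. Both $E$ and $O$ are pulled back under forgetting a unit, and (W2) holds for $\cW_i^\sharp$.
\end{obs}

\subsection{Orientations}

For a real vector space $U$, let $|U|$ be its orientation line, placed in degree $\dim U\bmod 2$. Tensor products follow the Koszul sign rule. Let $\fg$ be the Lie algebra of the automorphism group of the disk, and put
\[\fo=|TM|\otimes|E|^{-1},\qquad\fc=|\fg\oplus\R^N|^{-1},\qquad\fl_T=|\R\oplus\R^T|.\]

\begin{lemma}\label{lem:or}
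There are isomorphisms $\fo\cong\fc\otimes\bigotimes_{b\in B}\fl_{T(b)}$ with the following properties.
\begin{enumerate}[(1)]
\item They are invariant under relabeling the markings and under permuting the indices $i$. When a unit is forgotten, its factor $\fl_\emptyset$ is the orientation line of the fiber.
\item On a regular face with half-nodes of types $S$ and $S^c$, the isomorphism $\fo\cong|\R_{\mathrm{out}}|\otimes\fo_1\otimes\fo_2$ is induced by a trivialization $\gamma_S$ of $|\R_{\mathrm{out}}|\otimes\fc\otimes\fl_S\otimes\fl_{S^c}$. It depends only on $S$, equivariantly under permutations of $[N]$.
\item At an internal node, they are the product of the isomorphism for the disk with the complex orientations of the sphere and the normal direction.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to define the isomorphisms over smooth disks. Let $X$ be the set of markings that are legal for the $i$th structure, and choose a set $Q$ of $e_i$ unmarked boundary points. Evaluation at $Q$ is an isomorphism, and the grading orients the fibers there. This identifies $V_i:=\cW_i\oplus\R^X$ with $\R^{Q\sqcup X}$, up to positive rescalings.

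By \eqref{eq:rank}, the set $Q\sqcup X$ has odd cardinality, so its cyclic order orients $V_i$. When a point of $Q$ crosses a point of $X$, the grading and the cyclic order each contribute a sign. The orientation is therefore independent of $Q$, and we have identified $|V_i|$ with $|\R\epsilon_i|$. Together with $TM\oplus\fg\cong\R^B\oplus\C^I$ and the complex orientations, this defines the isomorphisms. Property (1) is clear.

For (2), choose $Q$ with the appropriate number of points on each side, and let $y$ be the legal half-node for the $i$th structure. On the side of $y$, the remaining points of $Q\sqcup X$ form a block of even length. The cyclic word of the smoothed disk is obtained by inserting this block into the word of the other side. If the block has orientation $o$ and the other side has orientation $o'$, then the side of $y$ has orientation $y\wedge o$ and the smoothed disk has orientation $o'\wedge o$.

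For $TM$, view the markings of $M_2$ as a small cluster. Its coordinates are the position of the first half-node, the size of the cluster, and a point of $M_2$, in which the second half-node is placed at infinity. Both identifications are the identity on the coordinates of the original markings. So they depend only on which half-node is legal for each $i$.

For (3), let two adjacent points of $Q$ collide and move off the boundary as a conjugate pair $\zeta,\bar\zeta$. For a local real function $f$, the two evaluations deform to $(f,f')$ and then to $(\operatorname{Re}f(\zeta),\operatorname{Im}f(\zeta))$. They thus give the complex orientation of the fiber at $\zeta$. Now place as many such points on the sphere as the rank of its Witten bundle.
\end{proof}

The line $\fl_{\{i\}}$ is even. We choose a generator of it, to be specified after Lemma~\ref{lem:base}, and use it for all simple markings of type $\{i\}$.

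\section{Boundary conditions and the disk potential}\label{sec:potential}

\subsection{Thom forms}

A \emph{Thom form} on a vector bundle $V\to M$ is a closed, compactly supported form $\Theta$ on $V$ of degree $\operatorname{rank}V$, with values in $|V|$ and fiber integral $1$. Its \emph{Euler form} is $\omega=0^*\Theta$. One may think of $\Theta$ as a smoothed multisection and of $\omega$ as its zero locus.

Given a generator of $\fo$, we define $\int_M\eta\wedge\omega$ using the local orientations $\fo\wedge|E|$ of $M$. It is zero unless $\eta$ has degree $\vdim M$. Stokes' theorem and Fubini's theorem hold for it with the same signs as for the integral of $\eta$ over an oriented zero locus.

\begin{lemma}\label{lem:extend}
Let $O\subseteq V$ be open, with nonempty convex fibers. Suppose Thom forms supported in $O$ are given on some faces of $M$ and agree on their intersections. Then they extend to a Thom form on $M$ supported in $O$.
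\end{lemma}

\begin{proof}
Choose a section of $O$ and a Thom form $\Theta_0$ concentrated close to it. For a Thom form $\Theta_1$ supported in $O$, push $\Theta_0\wedge\Theta_1$ forward along
\[(v_0,v_1,\lambda)\mapsto((1-\lambda)v_0+\lambda v_1,\lambda).\]
The result is a Thom form over $M\times[0,1]$, supported in $O$, that joins $\Theta_0$ to $\Theta_1$. Integrating over $\lambda$ gives a primitive of $\Theta_1-\Theta_0$ supported in $O$.

This construction commutes with restriction. Applied on the given faces, it yields primitives that agree on intersections. Such forms extend to a form $\chi$ on $V$ supported in $O$, by inclusion--exclusion in local charts and a partition of unity. Take $\Theta_0+d\chi$.
\end{proof}

\subsection{Systems}

A \emph{rooted space} is a space $M$ with internal twists in $\cN$ and a distinguished boundary marking, the \emph{root}. The other boundary markings are the \emph{inputs}. The \emph{output} is the complement of the type of the root. A rooted space is \emph{simple} if all its inputs are simple.

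On a regular face, the factor containing the root is the \emph{outer} factor. The other factor is the \emph{bubble}, which we root at its half-node. The output of the bubble is then the type of the new input of the outer factor.

\begin{definition}\label{def:system}
A \emph{system} is a choice, for every rooted space, of a Thom form $\Theta$ on $E$ supported in $O$, such that:
\begin{enumerate}[(i)]
\item the forms are invariant under relabeling the inputs and the internal markings;
\item on each regular face, $\Theta=\Theta_1\wedge\Theta_2$;
\item $\Theta$ is pulled back under forgetting a unit input, whenever the target is stable.
\end{enumerate}
A \emph{homotopy} is the same data on the spaces $M\times[0,1]$.
\end{definition}

By Observation~\ref{obs:O}, the Euler forms of a system vanish near the positive faces.

\begin{lemma}\label{lem:systems}
Systems exist. They can be constructed one space at a time, in the lexicographic order of $(|I|,|B|)$, with any choices made at earlier stages. The same holds for homotopies with one or both ends prescribed.
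\end{lemma}

\begin{proof}
The factors of a face, and the targets of forgetful maps, come earlier in this order.

Suppose first that $M$ has unit inputs. If forgetting them all makes it unstable, then $\kappa=0$ and $E=0$, and we take $\Theta=1$. Otherwise we define $\Theta$ by pullback. To check (ii), note that a regular face either maps to a regular face, or has a factor that becomes unstable. In the second case that factor has $E=0$, and the other factor maps onto the target by a forgetful map.

If $M$ has no unit inputs, then (ii) prescribes $\Theta$ on the regular faces, compatibly at the corners. Extend it by Lemma~\ref{lem:extend} and average over relabelings. For homotopies, treat the prescribed ends as additional faces.
\end{proof}

On a simple rooted space with output $S$, the trivialization $\gamma_S$ makes $\int_M\omega$ an element of the line $|\R^S|\subseteq\Lambda^{|S|}\R^N$. For $S=\emptyset$ this is a number, with the following sign convention. A face whose bubble has output $\emptyset$ is oriented, as a boundary, by three factors in this order: the counterclockwise position of the unit half-node, the other factor with that unit forgotten, and the bubble.

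\begin{definition}
For a system, define
\[m=\sum\frac{x^k}{k!}\,\frac{t^I}{|\Aut I|}\int_M\omega\ \in\ \R[x][[t]]\otimes\Lambda^*\R^N.\]
The sum is over the simple rooted spaces $M$, where $k_i$ is the number of inputs of type $\{i\}$ and $I$ is the multiset of internal insertions. The system is \emph{unobstructed} if $\int_M\omega=0$ whenever the output is nonempty. In that case $W^o:=m$.
\end{definition}

For output $S$ we have $\kappa=k-1_S$, so \eqref{eq:rank} gives
\begin{equation}\label{eq:vdim}
\vdim M=|S|+2\Big(|I|-1-\sum_jd_j-\sum_i\frac{A_i-\kappa_i}{r_i}\Big).
\end{equation}
Hence only even $|S|$ occur in $m$, and each coefficient of $t^I$ is a polynomial. The component of $m$ in $\Lambda^0$ has degree $1$ and charge $0$.

\subsection{Disks without internal markings}

Consider the rooted spaces with no internal markings, one distinguished input of arbitrary type $T$, and all other inputs simple. Their integrals, weighted by $x^k/k!$, define an $\R[x]$-linear operator $\delta$ on $\R[x]\otimes\Lambda^*\R^N$. It takes the line of $T$ to the line of the output.

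\begin{lemma}\label{lem:base}
For every system:
\begin{enumerate}[(1)]
\item $m|_{t=0}=\sum_iw_ix_i^{r_i}$ with $w_i=\pm1$;
\item up to a sign depending only on $p$, the operator $\delta$ acts on $\Lambda^p$ as the Koszul differential of a sequence $(\pm r_ix_i^{r_i-1})_i$;
\item the coefficient of $t_{\epsilon_i,0}\,x_i$ in $m$ is $\pm1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Without internal markings, $\kappa_i=r_i\mu_i$ with $\mu_i\ge0$. Write $|\mu|=\sum\mu_i$. Only two kinds of spaces will occur.

\emph{Triangles.} These have three boundary markings and $E=0$. They consist of two points, the two cyclic orders. The points have opposite signs, because $TM\oplus\fg\cong\R^B$ changes orientation and each $V_i$ is spanned by a single marking. So triangles contribute zero.

\emph{Associahedra.} These have $r_j+1$ boundary markings, all legal for the $j$th structure, and $E=\cW_j^\sharp$. Every face is $j$-positive. So the integral does not depend on $\Theta$, by Lemma~\ref{lem:extend} and Stokes' theorem, and it is the same on all $r_j!$ components.

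A half-node with $k$ markings behind it has twist $2(r_j-k)$ for $J_j^\sharp$. It follows that $J^\sharp_j$ has the same degree as $\omega^{\otimes2}(\sum_b b)$ on every component of every curve. Thus $E$ is the bundle of real quadratic differentials, which is the logarithmic cotangent bundle of $M$. Under this identification, $\ev_\nu$ is a multiple of the residue along the face, with a sign independent of the face. Up to sign, a section of $O$ is given by $df$, where $f$ is the sum of the logarithms of defining functions of the faces. Each component of $M$ is a polytope, so its Euler number is $\pm1$.

For (1), formula \eqref{eq:vdim} reads $|S|-2+2|\mu|=0$. Either $|S|=2$ and $\mu=0$, which gives a triangle, or $S=\emptyset$ and $\mu=\epsilon_j$, which gives associahedra.

For (2), we have $\kappa=k+1_T-1_S$ and $\vdim M=|S|-|T|-1+2|\mu|$. If $i\in T\setminus S$, then $\kappa_i\geq1$, so $\mu_i\geq1$. Therefore $\vdim M=0$ implies
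\[2|\mu|-1=|T|-|S|\le|T\setminus S|\le|\mu|.\]
If $\mu=0$, we get a triangle. Otherwise $\mu=\epsilon_j$, $T=S\sqcup\{j\}$, and $k=(r_j-1)\epsilon_j$. These are associahedra, and they contribute $\pm r_jx_j^{r_j-1}$.

It remains to examine the sign. For $i\neq j$ the space $V_i$ is spanned by a single marking. So the contribution is the product of the Euler number for the $j$th structure alone with an isomorphism $|\R^T|\to|\R^{T\setminus\{j\}}|$. By Lemma~\ref{lem:or}, these isomorphisms are equivariant under permutations of $[N]$, and so are the contractions with the dual of $\epsilon_j$. Permutations act transitively on the pairs $(T,j)$ with given $|T|$. Hence the two agree up to a sign that depends only on $|T|$.

For (3), the space is an interval and $E=\cW_i^\sharp$ has rank one. At the two ends, the internal point bubbles off at an $i$-positive node on one of the two boundary arcs. A nonzero section of $J_i$ has no zeros, so it has opposite signs, relative to the grading, on these arcs. The Euler number is therefore $\pm1$.
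\end{proof}

Changing the generator of $\fl_{\{i\}}$ replaces $x_i$ by $-x_i$. We fix it so that the coefficient in (3) is $+1$.

\subsection{Removing the obstruction}

\begin{prop}\label{prop:modify}
Let $l\ge1$, and suppose that $m$ lies in $\Lambda^0$ modulo $t^l$. Let $m_l$ be the part of $m$ of order $l$ in $t$.
\begin{enumerate}[(1)]
\item We have $\delta m_l=0$.
\item Let $c\in\R[x][[t]]\otimes\Lambda^*\R^N$ be of pure order $l$ in $t$, and suppose that each of its monomials corresponds to a simple rooted space with $\vdim=-1$. Then there is a new system, equal to the old one on spaces with $|I|<l$, for which $m_l$ is replaced by $m_l+\delta c$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), apply Stokes' theorem to $\omega$ on the simple rooted spaces with $|I|=l$ and $\vdim=1$. A regular face contributes the product of the integrals over its two factors.

Suppose the bubble has fewer than $l$ internal markings. Then its integral vanishes unless its output is $\emptyset$. In that case the outer factor has a unit input and an internal marking, so its form is pulled back from a space of smaller dimension, and its integral vanishes. The faces whose bubble has all $l$ internal markings give $\pm\delta m_l$, by Lemma~\ref{lem:or}(2). The signs depend only on the exterior degree, which $\delta$ lowers by one. This proves (1).

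For (2), use Lemma~\ref{lem:systems} to construct a homotopy that starts at the given system and is constant for $|I|<l$. When we reach a simple space with $|I|=l$ and $\vdim=-1$, we can give the integral of the Euler form over $M\times[0,1]$ any value. To do so, add $d(\lambda\chi)$ to the Thom form, where $\lambda\in[0,1]$ and $\chi$ is a relabeling-invariant form of degree $\dim M$, compactly supported over the interior of $M$. Choose these values according to the coefficients of $c$.

Now apply Stokes' theorem on $M\times[0,1]$, for $M$ simple with $|I|=l$ and $\vdim M=0$. If both factors of a face have fewer than $l$ internal markings, the homotopy is constant there and the face contributes zero. If the outer factor has all of them, the face contributes zero as in (1). The remaining faces give $\pm\delta c$, and the signs can be absorbed into $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
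By Lemma~\ref{lem:base}(1), any system is unobstructed modulo $t$. Suppose it is unobstructed modulo $t^l$, and let $m'_l$ be the part of $m_l$ of positive exterior degree. Then $\delta m_l'=0$ by Proposition~\ref{prop:modify}(1). The $x_i^{r_i-1}$ form a regular sequence, so Lemma~\ref{lem:base}(2) gives $m_l'=-\delta c$, with $c$ of exterior degree at least $3$.

The operator $\delta$ preserves $\kappa\bmod r$ and raises \eqref{eq:vdim} by one. So we may assume that the monomials of $c$ satisfy the congruences $\kappa_i\equiv A_i$ and have $\vdim=-1$. Proposition~\ref{prop:modify}(2) then gives a system that is unobstructed modulo $t^{l+1}$. The Thom form on each space changes only finitely many times, so the process converges.
\end{proof}

\begin{rmk}\label{rmk:obstructed}
For $N=2$, the operator $\delta$ is injective on $\Lambda^2$, so Proposition~\ref{prop:modify}(1) shows that every system is unobstructed. For $N\ge3$, applying Proposition~\ref{prop:modify}(2) to an unobstructed system with $c=t_{0,2}\,x_1x_2x_3\,\epsilon_1\wedge\epsilon_2\wedge\epsilon_3$ produces an obstructed one.
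\end{rmk}

\section{The volume form}\label{sec:volume}

Fix an unobstructed system. For $N$-forms, we write $\Omega\equiv\Omega'$ if the difference lies in the image of $\hbar d+dW^o\wedge$.

\subsection{Pointed spaces}

A \emph{pointed space} has no root, but has a distinguished internal marking $z_0$. We require its insertion $\ba=(a,d)$ to satisfy $a\in\cN$ or $d=0$. The other internal markings, indexed by $I$, have twists in $\cN$. A pointed space is \emph{simple} if all its boundary markings are simple. A regular face is the product of a pointed space and a bubble, which we root at its half-node.

A \emph{pointed system} is a choice of Thom forms on the pointed spaces, supported in $O$, that satisfies (i)--(iii) of Definition~\ref{def:system}. In (ii) we use the fixed system on the bubbles. In (iii) any unit may be forgotten, and the target may have $B=\emptyset$. No condition is imposed on a contracted boundary face.

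Forgetting all units gives an unstable space only if $z_0$ is the sole marking that is not a unit. Then $a=(r_i-1)_i$ and $d=0$, and $E=\R^N$ is trivialized by the rotation-invariant sections. In this case we require $\Theta$ to be pulled back from one Thom form on $\R^N$. The proof of Lemma~\ref{lem:systems} shows that pointed systems exist and that any two are homotopic. We fix one.

For $B\neq\emptyset$, let $\widehat M\to M$ be the circle bundle of isomorphisms $w$ from the disk to the unit disk with $w(z_0)=0$. On a nodal disk, $w$ is defined on the disk component nearest to $z_0$. It sends $z_0$, or the node leading to $z_0$, to $0$, and it is locally constant on the other components. The ratios of the values of $w$ at the markings are cross-ratios on the doubled curve, so these values are smooth functions on $\widehat M$.

Let $\theta_b=\frac1{2\pi}\arg w(b)$, and let $\xi$ be the generator of rotations, so that $d\theta_b(\xi)=1$. On a simple pointed space, put
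\[d\vartheta_i=\sum_{T(b)=\{i\}}d\theta_b,\qquad\tau=d\vartheta_1\wedge\cdots\wedge d\vartheta_N,\qquad\tau_i=(-1)^{i-1}\bigwedge_{j\ne i}d\vartheta_j,\qquad\rho=\iota_\xi\tau=\sum_in_i\tau_i.\]
The closed form $\rho$ descends to $M$. It vanishes if some $n_i$ is zero.

Given a connection form $\alpha$ on $\widehat M$, define $\tau^\alpha$ and $\tau_i^\alpha$ by replacing each $d\vartheta_j$ with $d\vartheta_j-n_j\alpha$. These forms descend to $M$, and
\begin{equation}\label{eq:taualpha}
\tau^\alpha=\tau-\alpha\wedge\rho,\qquad\sum_in_i\tau_i^\alpha=\rho.
\end{equation}

\begin{nn}
A generator of $\fc$, fixed in Section~\ref{sec:proofs}, orients all simple pointed spaces. For a family of forms $\eta$ on the simple pointed spaces with insertion $\ba$, write
\[\{\eta\}=\frac1{x_1\cdots x_N}\sum\frac{x^n}{n!}\,\frac{t^I}{|\Aut I|}\int_M\eta\wedge\omega.\]
\end{nn}

\begin{definition}\label{def:Omega}
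We set $\Omega_{\ba}=\{\rho\}\,dx$ and
\[\Omega^o=\Omega_{0,0}-\sum_{a\in\cN,\ d\ge0}t_{a,d+1}\,\Omega_{a,d}.\]
\end{definition}

Only spaces with $\vdim=N-1$ contribute. By \eqref{eq:rank}, the coefficient of $dx$ in $\Omega_{a,d}$ therefore has degree $d+\sum a_i/r_i$ and charge $a$.

Suppose $\eta_1,\ldots,\eta_N$ are families of forms such that $\eta_i=0$ whenever $n_j=0$ for some $j\ne i$. Then $v=\sum_i\{\eta_i\}\,x_i\,\iota_{\partial/\partial x_i}dx$ is an $(N-1)$-form without poles, and
\begin{equation}\label{eq:v}
dv=\Big\{\sum_in_i\eta_i\Big\}\,dx,\qquad dW^o\wedge v=\sum_ix_i\frac{\partial W^o}{\partial x_i}\{\eta_i\}\,dx.
\end{equation}

\begin{obs}\label{obs:faces}
Let $\eta$ be $\rho$ or $\tau^\alpha$, and assume that on each regular face $\alpha$ is pulled back from the pointed factor. Then so is $\eta$. In $\int_{\partial M}\eta\wedge\omega$, the positive faces contribute nothing. A regular face contributes an integral over the pointed factor times $\int\omega$ over the bubble. \emph{Since the system is unobstructed, the latter vanishes unless the output is $\emptyset$, and then it is a coefficient of $W^o$.}

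Consider such a face, with $k_i$ inputs of type $\{i\}$ on the bubble. The pointed factor has a unit, at some angle $\theta$, and its Euler form is pulled back from the space $M'$ in which this unit is forgotten. We may therefore first integrate $\eta$ over $\theta$. Denoting forms on $M'$ by primes, we have $d\vartheta_i=d\vartheta_i'+k_i\,d\theta$. Hence
\begin{equation}\label{eq:fiber}
\oint\rho=-\sum_ik_i\,\iota_\xi\tau_i',\qquad
\oint\tau^\alpha=\begin{cases}\sum_ik_i\,(\tau_i^{\alpha})'&\text{if $\alpha$ is pulled back from $M'$},\\ -\rho'&\text{if }\alpha=d\theta.\end{cases}
\end{equation}
If the unit is the only boundary marking of the pointed factor, then $\eta$ vanishes on the face, because $N\ge2$.
\end{obs}

\begin{lemma}\label{lem:indep}
Up to $\equiv$, the form $\Omega_{\ba}$ does not depend on the pointed system.
\end{lemma}

\begin{proof}
Join two pointed systems by a homotopy that is constant on the bubbles, and apply Stokes' theorem to $\rho\wedge\omega$ on $M\times[0,1]$. By Observation~\ref{obs:faces} and \eqref{eq:v}, the two forms $\Omega_{\ba}$ differ by $\pm dW^o\wedge v$. Here $v$ is built from $\eta_i=\iota_\xi\tau_i$, with integrals over $M'\times[0,1]$. Since $\sum n_i\eta_i=\iota_\xi\iota_\xi\tau=0$, we have $dv=0$. So the difference is $\pm(\hbar d+dW^o\wedge)v$.
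\end{proof}

\subsection{The differential equations}

By (W4), formula \eqref{eq:closed} still makes sense if one insertion is $\phi^c$ with $c\in\cN^{\mathrm{ext}}$, so that some of its twists $r_i-2-c_i$ may equal $-1$. This is the closed extended theory of \cite{BCTe}.

\begin{prop}\label{prop:flat}
For any insertion $\ba=(a,d)$ at $z_0$ and any $\bb=(b,d')$ with $b\in\cN$,
\[\hbar\frac{\partial\Omega_{\ba}}{\partial t_{\bb}}+\frac{\partial W^o}{\partial t_{\bb}}\,\Omega_{\ba}\equiv\sum_{c\in\cN^{\mathrm{ext}}}\lla\phi_a\psi^d,\phi_b\psi^{d'},\phi^c\rra\,\Omega_{c,0}.\]
\end{prop}

\begin{proof}
Consider the simple pointed spaces with a second distinguished internal marking $z_1$, with insertion $\bb$. Let $\alpha=\frac1{2\pi}d\arg w(z_1)$.

The function $w(z_1)$ vanishes exactly on the divisors $D$ along which an internal node separates $z_0$ and $z_1$ from the boundary. Near these divisors it is a nonvanishing function times the product of their smoothing parameters. So $\tau^\alpha$ is a smooth closed form on the real oriented blow-up of $M$ along them. We apply Stokes' theorem to $\tau^\alpha\wedge\omega$ there, sum with the weights of $\{\,\cdot\,\}$, and multiply by $dx$. There are three kinds of boundary terms.

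\emph{Regular faces with $z_1$ on the pointed factor.} By \eqref{eq:fiber} and \eqref{eq:v}, these contribute $dW^o\wedge v$, where $v$ is built from $\eta_i=\tau_i^\alpha$. By \eqref{eq:taualpha} and \eqref{eq:v}, we have $dv=\partial\Omega_{\ba}/\partial t_{\bb}$.

\emph{Regular faces with $z_1$ on the bubble.} Here $\alpha=d\theta$, so these contribute $-(\partial W^o/\partial t_{\bb})\,\Omega_{\ba}$.

\emph{Circle bundles over the divisors $D$.} The circles are oriented clockwise, and $\tau^\alpha=\tau-\alpha\wedge\rho$. So each divisor contributes $+\int_D\rho\wedge\omega$, computed on the coarse space of $D$. Let $\Xi$ be the total of these contributions.

The three terms add up to zero, so
\[\hbar\frac{\partial\Omega_{\ba}}{\partial t_{\bb}}+\frac{\partial W^o}{\partial t_{\bb}}\,\Omega_{\ba}-\Xi=(\hbar d+dW^o\wedge)v.\]

It remains to identify $\Xi$. The coarse space of $D$ is that of $M'\times K$. Here $K$ is a moduli space of spheres containing $z_0$ and $z_1$, and $M'$ is pointed at the node, with some insertion $(c,0)$. The half-node on the sphere has insertion $\phi^c$. The form $\rho$ is pulled back from $M'$.

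By (W2), $E|_D$ is an extension of $E_{M'}$ by the complex bundle $E_K$ whose Euler class is the integrand of \eqref{eq:closed}. We split it by choosing over $K$, for each $i$ with $c_i=r_i-1$, a linear extension of the value at the node to a section on the sphere. This splitting does not involve $M'$, so it is compatible with the faces of $M'$ and with forgetting units.

Fix $K$ and let $M'$ vary. We have two families of Thom forms on the spaces $D$. One is the restriction of the pointed system. The other is $\Theta_{M'}\wedge\Theta_K$, where $\Theta_K$ comes from a unitary connection on $E_K$. Both are supported in $O$ and satisfy (i)--(iii) with the same forms on the bubbles. The proofs of Lemmas~\ref{lem:systems} and~\ref{lem:indep} apply with $D$ in place of $M$. They show that the two families give the same contribution to $\Xi$ up to $\equiv$.

By Lemma~\ref{lem:or}(3), the second family contributes $\int_Ke(E_K)\cdot\Omega_{c,0}$. Summing over $K$ gives the right-hand side of the proposition.
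\end{proof}

\begin{prop}\label{prop:psi}
For $a\in\cN$, we have $\Omega_{a,d+1}\equiv-\hbar\,\Omega_{a,d}$ at $t=0$.
\end{prop}

\begin{proof}
We only need the pointed spaces in which $z_0$ is the only internal marking. For these, $\widehat M$ is the circle bundle of the tangent line at $z_0$. Since $a\in\cN$, the congruences force $n_i\geq1$ for all $i$, so some boundary marking is not a unit.

Connection forms make up an affine space. By the induction of Lemma~\ref{lem:systems}, we can choose connection forms $\alpha$ that are invariant under relabeling, pulled back from the pointed factor on regular faces, and pulled back under forgetting units. The form $d\alpha$ represents the Chern class of the tangent line, so $-d\alpha$ is the Euler form of the Thom form on $\CL_0$ defined by $\alpha$.

By Lemma~\ref{lem:indep}, we may compute $\Omega_{a,d+1}$ using the product of this Thom form with the pointed system for $(a,d)$. By \eqref{eq:taualpha}, $d\tau^\alpha=-d\alpha\wedge\rho$. Stokes' theorem and Observation~\ref{obs:faces} then give
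\[\Omega_{a,d+1}=\{d\tau^\alpha\}\,dx=dW^o\wedge v,\]
where $v$ is built from $\eta_i=\tau_i^\alpha$ for the insertion $(a,d)$. Since $dv=\Omega_{a,d}$, the claim follows.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{The mirror theorem}

We use the following standard facts about genus-zero $r$-spin theory \cite{JKV,PPZ}. If all twists are non-negative and one equals $r-1$, the Euler class of the Witten bundle vanishes. The invariants \eqref{eq:closed} satisfy the string equation and the topological recursion relation. Finally, $\langle\phi_1,\phi_1,\phi_{r-2},\phi_{r-2}\rangle=1/r$ in $r$-spin theory.

\begin{proof}[Proof of Theorem~\ref{thm:mirror}]
Until the last step, let $W_0$ stand for $W^o|_{t=0}=\sum w_ix_i^{r_i}$, and define $H$ accordingly. Put
\[\Psi_{\ba}=\big[e^{(W^o-W_0)/\hbar}\,\Omega_{\ba}\big]\in H[[t]].\]
Multiplication by the exponential intertwines $\hbar d+dW^o\wedge$ with $\hbar d+dW_0\wedge$. So Proposition~\ref{prop:flat} says that
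\begin{equation}\label{eq:qde}
\hbar\frac{\partial\Psi_{a,d}}{\partial t_{b,d'}}=\sum_{c\in\cN^{\mathrm{ext}}}\lla\phi_a\psi^d,\phi_b\psi^{d'},\phi^c\rra\,\Psi_{c,0}.
\end{equation}

\textbf{Step 1: initial values.} Degree and charge force $\Omega_{a,0}|_{t=0}=c_ax^adx$ for some constants $c_a$. For $a=0$, the space $M$ parameterizes $N$ points on a circle up to rotation, and $E=0$. The form $\rho$ is pulled back from the unit volume form on $(\R/\Z)^N/(\R/\Z)$, and all cyclic orders are oriented compatibly with this torus. Hence $c_0=\pm1$, and we choose the generator of $\fc$ so that $c_0=1$.

Suppose that $a$ and $a+\epsilon_j$ lie in $\cN$, and evaluate \eqref{eq:qde} at $t=0$ with $b=\epsilon_j$ and $d=d'=0$. At $t=0$ we have $\partial W^o/\partial t_{\epsilon_j,0}=x_j$, and $\partial\Omega_{a,0}/\partial t_{\epsilon_j,0}=0$ by degree and charge. We get $c_a[x^{a+\epsilon_j}dx]=c_{a+\epsilon_j}[x^{a+\epsilon_j}dx]$. Thus $c_a=1$ for all $a\in\cN$. Proposition~\ref{prop:psi} now gives
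\[\Psi_{a,d}|_{t=0}=(-\hbar)^d[x^adx],\qquad a\in\cN.\]

\textbf{Step 2: the extra states vanish.} Let $a\in\cN^{\mathrm{ext}}\setminus\cN$. Then $[x^adx]=0$, so $\Psi_{a,0}$ vanishes at $t=0$. In \eqref{eq:qde} for $\Psi_{a,0}$, the terms with $c\in\cN$ vanish, since one twist equals $r_i-1$ and none is negative. These $\Psi_{a,0}$ therefore satisfy a closed linear system with zero initial values, and they vanish identically. So we may restrict the sum in \eqref{eq:qde} to $c\in\cN$.

\textbf{Step 3: solving the equation.} We claim that, for $a\in\cN$,
\begin{equation}\label{eq:solution}
\Psi_{a,d}=(-\hbar)^d[x^adx]+\sum_{c\in\cN}\Big\langle\!\!\Big\langle\phi_a\psi^d,\frac{\phi^c}{\hbar-\psi}\Big\rangle\!\!\Big\rangle[x^cdx].
\end{equation}
The right-hand side satisfies \eqref{eq:qde}, by the topological recursion relation at the last marking. It has the initial values found in Step 1, and these determine the solution.

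The string equation gives
\[\Big\langle\!\!\Big\langle\phi_0,\frac{\phi^c}{\hbar-\psi}\Big\rangle\!\!\Big\rangle-\sum_{a,d}t_{a,d+1}\Big\langle\!\!\Big\langle\phi_a\psi^d,\frac{\phi^c}{\hbar-\psi}\Big\rangle\!\!\Big\rangle=\frac1\hbar\Big(t_{c,0}+\Big\langle\!\!\Big\langle\frac{\phi^c}{\hbar-\psi}\Big\rangle\!\!\Big\rangle\Big).\]
Substituting \eqref{eq:solution} into Definition~\ref{def:Omega}, we obtain \eqref{eq:main}.

\textbf{Step 4: the signs $w_j$.} Set all variables to zero except $s=t_{\epsilon_j,0}$, and take $a=(r_j-2)\epsilon_j$. Degree and charge force $W^o=W_0+sx_j$ and $\Omega_{a,0}=x^adx$. The coefficient of $s^2$ in $\Psi_{a,0}$ is therefore
\[\frac{[x_j^{r_j}dx]}{2\h bar^2}=-\frac{[dx]}{2w_jr_j\hbar}.\]
By \eqref{eq:solution}, it also equals $\frac1{2\hbar}\langle\phi_a,\phi_{\epsilon_j},\phi_{\epsilon_j},\phi^0\rangle[dx]=\frac{1}{2r_j\hbar}[dx]$. Hence $w_j=-1$.
\end{proof}

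\begin{proof}[Proof of Corollary~\ref{cor:primitive}]
At $t=0$, degree and charge show that $\partial\Omega^o/\partial t_{a,0}=0$ and that $\partial W^o/\partial t_{a,0}$ is a multiple of $x^a$. By \eqref{eq:main}, the multiple is $1$. So $W^o$ is a universal unfolding.

The classes $[x^adx]$ form a good basis in the sense of Saito \cite{HLSW}. By \cite{LLS}, the associated primitive form is the unique element $\zeta$ of the Brieskorn lattice of the unfolding such that
\[\big[e^{(W^o-W_0)/\hbar}\zeta\big]\in[dx]+\bigoplus_{a\in\cN}\hbar^{-1}\R[\hbar^{-1}][[t]]\,[x^adx],\]
and the coefficients of $\hbar^{-1}[x^adx]$ are the flat coordinates. By \eqref{eq:main}, $\Omega^o$ has this property, and these coefficients are the $t_{a,0}$.
\end{proof}

\subsection{Wall-crossing}

\begin{lemma}\label{lem:divfree}
If $f\in\R[x]$ and $[f\,dx]=0$ in $H$, then $f=\eta(W_0)$ for a divergence-free polynomial vector field $\eta$.
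\end{lemma}

\begin{proof}
Write $f\,dx=(\hbar d+dW_0\wedge)\sum_{j=p}^q\hbar^jv_j$ with $p\le0\le q$.

If $q>0$, then $dv_q=0$. Since $N\ge2$, we have $v_q=du$, and subtracting $(\hbar d+dW_0\wedge)\hbar^{q-1}u$ from the sum lowers $q$. If $p<0$, then $dW_0\wedge v_p=0$. By exactness of the Koszul complex, $v_p=dW_0\wedge u$, and subtracting $(\hbar d+dW_0\wedge)\hbar^pu$ raises $p$.

So we may assume $p=q=0$. Then $dv_0=0$ and $f\,dx=dW_0\wedge v_0$. Define $\eta$ by $\iota_\eta dx=v_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wall}]
Every element of $\cG$ is the exponential of a vector field that is $O(t)$. By Cartan's formula, applying it simultaneously to $W$ and $\Omega$ does not change the class $[e^{(W-W_0)/\hbar}\Omega]$.

For an unobstructed system, write $\Omega^o=h\,dx$. Then $h=1+O(t)$ has degree $0$ and charge $0$. The substitution $x_1\mapsto\int_0^{x_1}h\,dx_1$ lies in $\cG$ and pulls $dx$ back to $\Omega^o$. Its inverse therefore takes $W^o$ to a homogeneous deformation that satisfies \eqref{eq:main} with $dx$ in place of $\Omega^o$.

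Let $W$ and $W'$ be two homogeneous deformations with this property, and suppose they agree modulo $t^l$. The part $f$ of $W'-W$ of order $l$ satisfies $[f\,dx]=0$. By Lemma~\ref{lem:divfree}, $f=\eta(W_0)$ with $\eta$ divergence-free, and we may take $\eta$ of order $l$, degree $0$, and charge $0$. Then $\exp(\eta)W$ and $W'$ agree modulo $t^{l+1}$. By induction, $W$ and $W'$ differ by a volume-preserving element of $\cG$. This proves the first assertion of (2). It also shows that all disk potentials lie in one $\cG$-orbit.

It remains to show that every $W'$ in this orbit is a disk potential. Suppose we have an unobstructed system with $W^o\equiv W'\bmod t^l$, and write $W'=\exp(\eta)W^o$. The series $W'-W^o$ and $\eta(W^o)$ have the same lowest-order term, so they agree modulo $t^{l+1}$.

The partial derivatives of $W^o$ deform a regular sequence. So an element of order at least $l$ in the ideal they generate has its part of order $l$ in the Jacobian ideal of $W_0$. By Lemma~\ref{lem:base}(2), the part of $W'-W^o$ of order $l$ is therefore $\delta c$, for a vector field $c$ of degree $0$ and charge $0$. By \eqref{eq:vdim}, the monomials of $c$ correspond to spaces with $\vdim=-1$.

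Apply Proposition~\ref{prop:modify}(2) with this $c$, and then remove the obstructions of order greater than $l$ as in the proof of Theorem~\ref{thm:exist}. We obtain an unobstructed system with $W^o\equiv W'\bmod t^{l+1}$, unchanged on the spaces with $|I|<l$. The limit as $l\to\infty$ has disk potential $W'$.
\end{proof}

\end{document}
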